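\documentclass{amsart}
\usepackage{amsmath,amssymb,combelow,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\def\fg{{\mathfrak{g}}}
\def\fsl{{\mathfrak{sl}}}
\def\BC{{\mathbb{C}}}
\def\BF{{\mathbb{F}}}
\def\BN{{\mathbb{N}}}
\def\BR{{\mathbb{R}}}
\def\BZ{{\mathbb{Z}}}
\def\CC{{\mathcal{C}}}
\def\CE{{\mathcal{E}}}
\def\CL{{\mathcal{L}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CO{{\mathcal{O}}}
\def\CS{{\mathcal{S}}}
\def\CV{{\mathcal{V}}}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\UU{U_q(L\fg)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dg}{dg}

\begin{document}

\title[Unique factorization for quantum loop algebras]{\Large{\textbf{Unique factorization of simple modules over quantum loop algebras}}}
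\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that every simple finite-dimensional module of an untwisted quantum loop algebra is a tensor product of prime modules in exactly one way, up to the order of the factors. \end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Prime modules}

Let $\fg$ be a finite-dimensional simple complex Lie algebra, and let $q \in \BC^*$ be of infinite order. The simple finite-dimensional modules
$$
\UU \curvearrowright L(a)
$$
of type 1 are indexed by the monoid $P_+$ of dominant $\ell$-weights (\cite{CP Guide}), which we write additively. Following Chari and Pressley (\cite{CP Prime}), a non-trivial simple module is called \textbf{prime} if it is not a tensor product of two non-trivial modules. For dimension reasons, every simple module can be written as
\begin{equation}
\label{eqn:factorization}
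L(a) \cong L(a_1) \otimes \dots \otimes L(a_n)
\end{equation}
with prime factors. Prime modules have been studied extensively, see for instance \cite{CMY, HL, H} and the recent \cite{HKLP}. However, to our knowledge it has remained open whether \eqref{eqn:factorization} is unique. The main known cases are the following.

\medskip

\begin{itemize}[leftmargin=*]

\item For $\fg = \fsl_2$, the prime factors are the $q$-strings of \cite{CP sl2}. There is a similarly explicit answer for snake modules (\cite{DLL}).

\medskip

\item If $[L(a)]$ is a cluster monomial in one of the monoidal categorifications of \cite{HL, KKOP}, uniqueness follows from the irreducibility of cluster variables (\cite{GLS}).

\end{itemize}

\medskip

All these modules are real, i.e. their tensor squares are simple. Non-real modules exist by \cite{L}, and most tools for tensor products (such as \cite{KKKO}) need one factor to be real. The Grothendieck ring is factorial (\cite{FR}), but this does not settle the question, because nothing forces a divisor of a simple class to be a simple class. Our main result makes no assumption on $\fg$ or on the module.

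\medskip

\begin{theorem}
\label{thm:main}
For any $a \in P_+$, the prime factors in \eqref{eqn:factorization} are unique up to isomorphism and reordering.
\end{theorem}

\medskip

We will deduce it from the existence of common refinements.

\medskip

\begin{theorem}
\label{thm:refinement}
If $L(a_1) \otimes L(a_2) \cong L(b_1) \otimes L(b_2)$ is simple, then there exist $c_{11}, c_{12}, c_{21}, c_{22} \in P_+$ such that
$$
L(a_j) \cong L(c_{j1}) \otimes L(c_{j2}) \quad \text{and} \quad L(b_j) \cong L(c_{1j}) \otimes L(c_{2j}), \qquad j \in \{1,2\}.
$$
\end{theorem}

\medskip

\subsection{Poles of $R$-matrices}

The $\ell$-weights of $L(a)$ have the form $a-v$, where $v$ is a sum of the simple $\ell$-roots $A_{i,\gamma}$ of \cite{FR}. An $\ell$-weight $b$ is a tuple of rational functions $b_i(z)$. We let $\langle A_{i,\gamma}, b \rangle$ be the order of vanishing of $b_i(z)$ at $z = \gamma$, and we extend this notation linearly to $\langle v,b\rangle$. Let $o(a,b) \geq 0$ be the order of the pole at $u=1$ of the normalized $R$-matrix
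$$
R_{a,b}(u) : L(a) \otimes L(b)(u) \longrightarrow L(b)(u) \otimes L(a).
$$
On the way to Theorem \ref{thm:main}, we show that this number can be read off from the $q$-character of either factor. Below, $a^-$ denotes the lowest $\ell$-weight of $L(a)$.

\medskip

\begin{theorem}
\label{thm:poles}
For all $a,b \in P_+$, we have
\begin{equation}
\label{eqn:poles}
o(a,b) = \max_{L(a)_{a-v} \neq 0} \langle v,b \rangle = \max_{L(b)_{b-v'} \neq 0} \Big( \langle a-a^-, b \rangle - \langle v', a^- \rangle \Big).
\end{equation}
\end{theorem}

\medskip

The link between poles and $q$-characters goes back to \cite{FM}. Formulas of this kind for cluster monomials, and for certain subcategories, are the subject of \cite{C, F}.

\medskip

\subsection{General linear groups}

Let $\mathsf{F}$ be a non-archimedean local field. Call an irreducible smooth complex representation of $GL_n(\mathsf{F})$, $n \geq 1$, prime if it is not induced from a proper parabolic subgroup. Schur-Weyl duality turns Theorem \ref{thm:main} into the following statement, in which $\times$ is normalized parabolic induction.

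\medskip

\begin{corollary}
\label{cor:gl}
Every irreducible smooth representation of $GL_n(\mathsf{F})$ is isomorphic to $\pi_1 \times \dots \times \pi_k$ for a unique multiset of prime representations $\pi_1,\dots,\pi_k$.
\end{corollary}

\medskip

\subsection{Shuffle algebras}

Our starting point is the idea of Hernandez and Negu\cb{t} (\cite{HN}, building on \cite{N}) that a simple module is the quotient of a shuffle algebra by the radical of a contour integral. Each $\ell$-weight space is then governed by the residue at a single point. Shuffle methods were also used in \cite{NW} to compare twisted and untwisted $q$-characters. We use the residues to compare $L(a)$ with $L(pa)$ for large primes $p$: every residue $\mathsf{I}_1$ which occurs for the former has a thickening $\mathsf{I}_p$ which occurs for the latter, and
\begin{equation}
\label{eqn:congruence}
\mathsf{I}_p \equiv \mathsf{I}_1 \mod p.
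\end{equation}

In Section \ref{sec:polytopes}, we prove \eqref{eqn:congruence} and deduce Theorem \ref{thm:poles}. In Section \ref{sec:factorizations}, we obtain the $c_{jk}$ of Theorem \ref{thm:refinement} from greatest common divisors of $q$-characters, and Theorem \ref{thm:poles} shows that the $R$-matrices between the $L(c_{jk})$ have no poles. For non-real modules, this does not imply that their tensor products are simple. We close the gap by applying \eqref{eqn:congruence} a second time, which shows that a certain face of the tensor product is controlled by an algebraic group. Corollary \ref{cor:gl} is proved in Section \ref{sec:hecke}.

\bigskip

\section{Quantum loop algebras}
\label{sec:quantum}

In this Section we collect the known results that we need, and we put the residue description of simple modules in a homogeneous form.

\subsection{Basic notations}

Our conventions are those of \cite[Section 2]{HN}. Thus $(d_{ij})_{i,j \in I}$ is the symmetrized Cartan matrix,
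$$
\zeta_{ij}(z) = \frac {z-q^{-d_{ij}}}{z-1},
$$
and $U = \UU$ is generated by the coefficients of currents $e_i(z), f_i(z), \ph_i^\pm(z)$. The latter generate the commutative subalgebra $U^0$. Among the relations are
$$
\ph_j^\pm(z') f_i(z) = f_i(z) \ph^\pm_j(z') \frac {\zeta_{ij}(z/z')}{\zeta_{ji}(z'/z)}, \qquad [e_{i,d},f_{j,d'}] \in \delta_{ij} U^0.
$$
We write $\sigma$ for the anti-involution which fixes $U^0$ and exchanges $e_i(z)$ with $f_i(z)$. The pull-back of a module $M$ under the substitution $z \mapsto z/u$ in all currents is denoted by $M(u)$.

\subsection{Finite-dimensional modules}
\label{sub:modules}

Let $P$ be the free abelian group of $\ell$-weights of finite-dimensional type 1 modules, and let $M = \bigoplus_{x \in P} M_x$ be the decomposition into generalized eigenspaces for $U^0$. We identify $\alpha = (i,\gamma) \in I \times \BC^*$ with the simple $\ell$-root $A_{i,\gamma}$, whose inverse is the tuple $(\zeta_{ij}(\gamma/z)/\zeta_{ji}(z/\gamma))_{j \in I}$. These elements are a basis of a subgroup $Q \subset P$, and they generate a monoid $Q_+$. The pairing $\langle \cdot,\cdot \rangle : Q \times P \rightarrow \BZ$ of the Introduction is antisymmetric on $Q$. We will use the following facts.

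\medskip

\begin{enumerate}[leftmargin=*, label=(\alph*)]

\item (\cite{FR, FM}) The $q$-character $\chi_q(M) = \sum_x \dim (M_x) [x]$ embeds the Grothendieck ring $K$ in $\BZ[P]$, and $K$ is a polynomial ring. The $\ell$-weights of $L(a)$ lie in $a - Q_+$, and $L(a)_a$ is spanned by a vector $|a\rangle$. The lowest $\ell$-weight satisfies $(a+b)^- = a^-+b^-$.

\medskip

\item (\cite[Section 6]{FM}) There is a Hopf automorphism of $U$ (a diagram automorphism composed with a spectral shift) whose pull-back sends every simple module to its dual.

\medskip

\item (\cite{MY}) We have $e_{i,d} = \sum_{\alpha = (i,\gamma)} e_{\alpha,d}$ on any $M$, where $e_{\alpha,d} (M_x) \subseteq M_{x+\alpha}$ and $\gamma^{-d} e_{\alpha,d}$ is polynomial in $d$. The same holds for $f_{i,d}$, with $x-\alpha$ instead of $x+\alpha$.

\end{enumerate}

\medskip

It follows from (c) that $[e_{\alpha,d}, f_{\beta,d'}]$ vanishes if $\alpha \neq \beta$, and lies in the image of $U^0$ if $\alpha = \beta$. Products of the $e_{\alpha,d}$ (respectively $f_{\alpha,d}$) will be called \textbf{raising} (respectively \textbf{lowering}) \textbf{words}. The \textbf{depth} of an $\ell$-weight $a-v$ of $L(a)$ is $|v| = \sum_\alpha v_\alpha$, and similarly for tensor products. We write $N(g) \subset P \otimes \BR$ for the Newton polytope of $g \in \BZ[P]$, and abbreviate $N(a) = N(\chi_q(L(a)))$.

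\subsection{Residues}
\label{sub:residues}

An ordering of $v \in Q_+$ is a sequence $\alpha_s = (i_s,\gamma_s)$, $1 \leq s \leq n$, with sum $v$. Given a variable $z_s$ of color $i_s$ for each $s$, we drop the colors from $\zeta_{i_ri_s}(z_r/z_s)$ and $a_{i_s}(z_s)$. The subalgebra generated by the $f_{i,d}$ is identified with the shuffle algebra $\CS$, which is spanned by
$$
F = \Sym \widetilde{F}, \qquad \widetilde{F} = g(z_1,\dots,z_n) \prod_{r<s} \zeta(z_r/z_s)
$$
for Laurent polynomials $g$. Let $\widehat{\CS}_v$ be the completion of the relevant graded piece of $\CS$, as a module over color-symmetric Laurent polynomials, at the point $(\gamma_1,\dots,\gamma_n)$.

\medskip

\begin{theorem}
\label{thm:residue}
(\cite[Theorem 1.2, Subsections 3.3-3.4]{HN}, \cite{N}) The map $F \mapsto F|a\rangle$ identifies $L(a)_{a-v}$ with the quotient of $\widehat{\CS}_v$ by the radical of the pairing
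\begin{equation}
\label{eqn:pairing}
(E,F) \mapsto \int_{|z_1-\gamma_1| \ll \dots \ll |z_n-\gamma_n| \ll 1} \frac {\widetilde{E} \cdot F \cdot \prod_s a(z_s)}{\prod_{r \neq s} \zeta(z_r/z_s)} \prod_s \frac {dz_s}{2\pi i z_s}.
\end{equation}
Up to a non-zero constant, this pairing is the coefficient of $|a\rangle$ in $\sigma(E)F|a\rangle$.
\end{theorem}

\medskip

In particular, the pairing is symmetric, and color-symmetric functions which are regular at $(\gamma_1,\dots,\gamma_n)$ act on $L(a)_{a-v}$.

Let $z_s = \gamma_s \exp(t_s)$. For $\alpha = (i,\gamma)$ and $\beta = (j,\gamma')$, put
$$
n_{\alpha\beta} = \begin{cases} 1 &\text{if } d_{ij} \neq 0 \text{ and } \gamma = \gamma' q^{-d_{ij}}, \\ -1 &\text{if } \alpha = \beta, \\ 0 &\text{otherwise,} \end{cases} \qquad \nu(v,v') = \sum_{\alpha,\beta} v_\alpha v'_\beta n_{\alpha\beta}.
$$
We abbreviate $n_{rs} = n_{\alpha_r\alpha_s}$. Up to a unit, $\zeta(z_r/z_s)$ equals $(t_r-t_s)^{n_{rs}}$, except that it has an additional simple pole when $\gamma_r = \gamma_s$ and $d_{i_ri_s}<0$. This condition is symmetric in $r$ and $s$. So we remove the additional poles by multiplying all of $\widehat{\CS}_v$ by the corresponding product of linear factors, whose square cancels in \eqref{eqn:pairing}. The units can be absorbed into $g$. Then $\widehat{\CS}_v$ becomes the completion of the graded space $S_v$ spanned by the polynomials
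\begin{equation}
\label{eqn:generators}
\Sym \left[ t_1^{k_1} \dots t_n^{k_n} \prod_{r<s} (t_r-t_s)^{n_{rs}} \right]
\end{equation}
for all orderings of $v$ and all $k_s \geq 0$, where we only permute variables with the same $\alpha_s$. After dividing the integrand by a symmetric unit, pairing with \eqref{eqn:generators} becomes
\begin{equation}
\label{eqn:functionals}
F \mapsto \int_{|t_1| \ll \dots \ll |t_n|} \frac {F \cdot \prod_s t_s^{k_s+\langle \alpha_s,a \rangle}}{\prod_{r<s}(t_s-t_r)^{n_{sr}}} \prod_s \frac {dt_s}{2\pi i}.
\end{equation}
Thus $L(a)_{a-v}$ is the quotient of $S_v$ by the common kernel of the functionals \eqref{eqn:functionals}, and so it is graded. Homogeneous elements $E,F$ can only pair non-trivially if $\deg E + \deg F$ equals
$$
D(a,v) = \nu(v,v) - \langle v,a \rangle.
$$
Hence the set of values taken on $L(a)_{a-v}$ by the \textbf{centered degree}
$$
\dg F = 2\deg F - D(a,v)
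$$
is symmetric around $0$.

\subsection{Tensor products}
\label{sub:tensor}

The symbol $\otimes$ refers to the Drinfeld-Jimbo coproduct. Let $\CO$ be a ring of formal power series in finitely many variables, with fraction field $\BF$. A \textbf{family} is an $\CO$-linear representation
$$
M = L(a_1)(u_1) \otimes \dots \otimes L(a_n)(u_n)
$$
whose parameters $u_j \in \CO$ have constant term 1. By Hensel's lemma, the $\ell$-weight decomposition of the special fiber lifts to $M = \bigoplus_x M_x$, with projectors in the image of $U^0 \otimes \CO$. Fact (c) applies to the finite-dimensional quotients of $M$, so raising and lowering words make sense on $M$, and they obey the same commutation rules.

Suppose that the parameters of a family $M$ are different from those of a family $M'$. Then the Drinfeld coproduct
\begin{gather}
\Delta(e_i(z)) = e_i(z) \otimes 1 + \ph_i^+(z) \otimes e_i(z), \qquad \Delta(\ph_i^\pm(z)) = \ph_i^\pm(z) \otimes \ph_i^\pm(z), \notag \\
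\Delta(f_i(z)) = 1 \otimes f_i(z) + f_i(z) \otimes \ph_i^-(z) \label{eqn:coproduct}
\end{gather}
defines an action on their tensor product over $\BF$. The two coproducts are conjugate under a unitriangular factor of the universal $R$-matrix, which lowers the first tensor factor and raises the second (\cite{KT, EKP}, see also \cite{D}). The resulting identification is the unique unitriangular one which matches generalized eigenspaces of $U^0$ over $\BF$, so it is natural and associative. We will use it throughout, in the following form. The same $U \otimes \BF$-module contains two $\CO$-lattices:

\medskip

\begin{itemize}[leftmargin=*]

\item the lattice $M \boxtimes M'$ spanned by the vectors $m \boxtimes m'$, in terms of which the action is given by \eqref{eqn:coproduct};

\medskip

\item the $U$-stable lattice $M \otimes M'$, which has a basis of the form
\begin{equation}
\label{eqn:triangular}
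m \boxtimes m' + \Big( \text{terms over } \BF \text{ whose second factor has smaller depth} \Big).
\end{equation}
Here $m,m'$ run over bases of the various $M_x, M'_{x'}$, and the vector \eqref{eqn:triangular} lies in $(M \otimes M')_{x+x'}$.

\end{itemize}

\medskip

We will also need the shuffle form of \eqref{eqn:coproduct}, see \cite[Subsection 2.6]{HN}. To compute the action of $F \in \CS$ on the highest vector of $L(a)(u_1) \boxtimes \dots \boxtimes L(a)(u_p)$, one splits the variables into groups $Z_1,\dots,Z_p$ and applies
\begin{equation}
\label{eqn:coproduct shuffle}
F(Z_1,\dots,Z_p) \prod_{j<k} \frac {\prod_{z \in Z_j} a(z/u_k)}{\prod_{z \in Z_j, z' \in Z_k} \zeta(z/z')},
\end{equation}
with the variables $Z_j$ acting on the $j$-th factor.

\subsection{$R$-matrices}
\label{sub:r-matrices}

Let $u = \exp(\eps)$. The normalized $R$-matrix $R_{a,b}(u)$ is the unique intertwiner which matches the highest vectors. By \eqref{eqn:coproduct}, it acts on the block $L(a)_{a-v} \boxtimes L(b)(u)_{b-v'}$ as the flip composed with multiplication by
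\begin{equation}
\label{eqn:r}
\prod_z b(z/u)^{-1} \prod_{z'} a(uz') \prod_{z,z'} \frac {\zeta(z/uz')}{\zeta(uz'/z)},
\end{equation}
where $z$ and $z'$ run over the variables of the two factors. Indeed, adding one variable to either factor shows that \eqref{eqn:r} intertwines the $f_i(z)$. The only eigenvalue of \eqref{eqn:r} is obtained by setting each variable equal to the corresponding $\gamma$, and its pole at $\eps = 0$ has order
\begin{equation}
\label{eqn:omega}
\omega(a,v;b,v') = \langle v,b \rangle - \langle v',a-v \rangle = \langle v,b \rangle - \langle v',a \rangle + \nu(v',v) - \nu(v,v').
\end{equation}
For any $x \in P$, consider the operator
$$
T_x = \prod_z x(z/u)^{-1} \in \End(L(a))((\eps)),
$$
so that $T_{x+x'} = T_xT_{x'}$. If $L(b)_x$ is a line, then \eqref{eqn:r} acts on $L(a) \boxtimes L(b)(u)_x$ as a scalar multiple of $T_x$. For $x = b$, the scalar is 1.

Let $M$ be a tensor product of simple modules, with highest $\ell$-weight $s$. We write $R_{M,b}(u)$ for the composition of normalized $R$-matrices that moves $L(b)(u)$ across $M$. It is proportional to the action of the universal $R$-matrix, so it respects submodules of $M$. By comparing eigenvalues in \eqref{eqn:r}, we see that
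\begin{equation}
\label{eqn:subquotient}
R_{M,b}(u) \text{ induces } \eps^{-\langle v,b \rangle} \cdot (\text{unit}) \cdot R_{s-v,b}(u) \text{ on a subquotient } L(s-v).
\end{equation}

We write $a \perp b$ if $o(a,b) = o(b,a) = 0$. Since $R_{b,a}$ is inverse to $R_{a,b}$, this says that $R_{a,b}(u)$ is regular and invertible at $u=1$. We note two consequences.

\medskip

\begin{enumerate}[leftmargin=*, label=(\alph*), start=4]

\item If $L(a) \otimes L(b)$ is simple, then $a \perp b$. Indeed, the leading coefficient of $R_{a,b}(u)$ is injective, so it cannot kill the highest vector. The same goes for $R_{b,a}(u)$, as $K$ is commutative.

\medskip

\item If $a \perp c$ and $b \perp c$, then $s \perp c$ for any subquotient $L(s)$ of $M = L(a) \otimes L(b)$. Indeed, $R_{M,c}(u)$ is regular and invertible, hence so is the map it induces on $L(s)$.

\end{enumerate}

\bigskip

\section{Newton polytopes and poles}
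\label{sec:polytopes}

We now study the faces of the polytopes $N(a)$, and then we prove Theorem \ref{thm:poles}.

\subsection{Faces}
\label{sub:faces}

Fix a linear form $\xi : P \rightarrow \BR$. For a module or a family $M$, let $M^\xi$ be the sum of the non-zero $M_x$ with $\xi(x)$ maximal. The projector $\pi$ onto $M^\xi$ lies in the image of $U$, so the \textbf{face algebra} $H = \pi U \pi$ acts on $M^\xi$. The composition factors of this $H$-module are the spaces $S^\xi$, where $S$ runs over the composition factors of $M$ that reach the maximum of $\xi$. Non-isomorphic $S$ give non-isomorphic $H$-modules. A word will be called \textbf{parallel} if it preserves the value of $\xi$.

\medskip

\begin{lemma}
\label{lem:face}
The algebra $H$ is spanned by the operators $FhE$, and also by the operators $EhF$, where $h \in U^0$ and $E,F$ are parallel raising and lowering words.
\end{lemma}

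\begin{proof} Consider a product of elements of $U^0$ and operators $e_{\alpha,d}, f_{\alpha,d}$ which preserves $\xi$. Modulo products with fewer $e$'s and $f$'s, it is a combination of terms $FhE$, and also a combination of terms $EhF$. The weights of $E$ and $F$ are the same in all these terms. If they are not parallel, then one of $E$ and $F$ increases $\xi$ and kills $M^\xi$, so we put that one on the right. We conclude by induction on the length. \end{proof}

If $L$ is simple, then the usual highest weight argument shows that $L^\xi$ has a one-dimensional \textbf{top} $\ell$-weight space. It generates $L^\xi$ under parallel lowering words, and every non-zero $\ell$-weight vector of $L^\xi$ is sent to a non-zero top vector by some parallel raising word. There is likewise a \textbf{bottom} line.

The following property is called valuative independence in \cite{CMMM}, where it is proved for theta functions.

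\medskip

\begin{proposition}
\label{prop:valuative}
If $[L(a)]$ has non-zero coefficient in $g \in K$, then $N(a) \subseteq N(g)$.
\end{proposition}

\begin{proof} Let $\xi$ be injective on the $\ell$-weights of the simple modules which occur in $g$. Suppose that two such modules $S \not\cong S'$ have the same $\xi$-maximal $\ell$-weight $x$. The face algebra of $S \oplus S'$ is $\End(S_x) \times \End(S'_x)$. By Lemma \ref{lem:face} it is also the image of $U^0$, which is a local ring. This is impossible. Hence the $\xi$-maximal terms of the simple constituents of $g$ are distinct, and the largest of them survives in $g$. Therefore $\max_{N(a)} \xi \leq \max_{N(g)} \xi$ for generic $\xi$. \end{proof}

\subsection{Regularity of intertwiners}

Let $M$ be a family, and let $L = L(b)(u)$ with $u$ different from the parameters of $M$. Let $L_0$ be the top line of $L^\xi$, and put
$$
\CM = (M \otimes L)^\xi, \quad \CM' = (L \otimes M)^\xi, \quad \CN = M^\xi \boxtimes L_0, \quad \CN' = L_0 \boxtimes M^\xi.
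$$
Over $\BF$, we grade $\CM$ and $\CM'$ by the depth in the factor $L$, counted from $L_0$. Let $\CM_{\leq k} \subseteq \CM$ and $\CM'_{\geq k} \subseteq \CM'$ consist of the vectors supported in the indicated depths. By \eqref{eqn:triangular},
\begin{equation}
\label{eqn:graded}
\CM_{\leq k} \text{ and } \CM'_{\geq k} \text{ project onto the depth } k \text{ parts of } M^\xi \boxtimes L^\xi \text{ and } L^\xi \boxtimes M^\xi.
\end{equation}
In particular $\CM_{\leq 0} = \CN$ and $\pr(\CM') = \CN'$, where $\pr$ is the projection to depth 0.

\medskip

\begin{lemma}
\label{lem:regular}
Let $R : M \otimes L \rightarrow L \otimes M$ be an intertwiner defined over $\BF$. If $R(\CN) \subseteq \CN'$, then $R(\CM) \subseteq \CM'$. When $M$ has a single simple factor, the same holds with $\CN$ and $\CN'$ built from the bottom line of $M^\xi$ and the whole of $L^\xi$.
\end{lemma}

\begin{proof} By \eqref{eqn:coproduct}, a parallel lowering word $F$ sends $m \boxtimes l$ to $m \boxtimes Fl$ plus terms of smaller depth. So \eqref{eqn:graded} and induction on $k$ give $\CM = \sum_F F\CN$. Dually, we claim that for $w \in \CM' \otimes \BF$,
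\begin{equation}
\label{eqn:cogeneration}
w \in \CM' \quad \Leftrightarrow \quad \pr(Ew) \in \CN' \text{ for all parallel raising words } E.
\end{equation}
Only $\Leftarrow$ needs proof. Let $w_k$ be the component of $w$ of smallest depth. For $E$ of length $k$ we have $\pr(Ew) = (E \boxtimes 1)w_k$, and so $w_k \in L^\xi \boxtimes M^\xi$. By \eqref{eqn:graded} we can remove $w_k$ by subtracting an element of $\CM'_{\geq k}$, and then repeat the argument.

Now take $w_0 \in \CN$ and parallel words $E,F$. Write $EF = \sum F'hE'$ on $\CM$ by Lemma \ref{lem:face}. Then
$$
\pr(ERFw_0) = \sum \pr(F'R(hE'w_0)).
$$
We have $hE'w_0 \in \CN$, so $R(hE'w_0) = \pr(w')$ for some $w' \in \CM'$. As $F'$ does not decrease the depth, the corresponding summand is $\pr(F'w') \in \CN'$. By \eqref{eqn:cogeneration} we get $RFw_0 \in \CM'$. The last sentence of the Lemma follows by exchanging the roles of the two factors, and of raising and lowering words. \end{proof}

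\subsection{Thickening residues}

For $b \in P$ and $v \in Q_+$, define symmetric polynomials $c_k(b)$ by
$$
\sum_{k \geq 0} c_k(b) \lambda^k = \prod_s (1+\lambda t_s)^{-\langle \alpha_s,b \rangle}.
$$
The following statement is the technical heart of the paper. We first show how it implies Theorem \ref{thm:poles}, and prove it afterwards.

\medskip

\begin{lemma}
\label{lem:thickening}
Let $F \in S_v$ be of the form \eqref{eqn:generators}, and suppose that $c_k(b)F$ is non-zero in $L(a)_{a-v}$. Then for every large enough prime $p$, there exist $l \geq pk$ and a homogeneous $F^{(p)} \in S_{pv}$ of degree $p^2 \deg F$, such that $c_l(b)F^{(p)}$ is non-zero in $L(pa)_{pa-pv}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:poles}] Let $\tau(a,b)$ and $\tau'(a,b)$ be the two maxima in \eqref{eqn:poles}. By \eqref{eqn:omega}, they are the largest pole orders of the eigenvalues of \eqref{eqn:r} on $L(a) \boxtimes L(b)_b$ and on $L(a)_{a^-} \boxtimes L(b)$, respectively. Apply Lemma \ref{lem:regular} with $\xi = 0$ to the maps $\eps^d R_{a,b}(u)$. Together with \eqref{eqn:graded}, it shows that $o(a,b)$ is the pole order of the operator \eqref{eqn:r} on either of these two spaces. In particular $o \geq \tau$ and $o \geq \tau'$.

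Replacing $b$ by $nb$ raises the first operator to the $n$-th power, and replacing $a$ by $na$ does the same to the second. On each $\ell$-weight space, these operators are scalar multiples of $1+X$ with $X$ nilpotent, and the pole order of $(1+X)^n$ is bounded independently of $n$. Hence
\begin{equation}
\label{eqn:upper}
o(a,nb) \leq n\tau(a,b) + C \quad \text{and} \quad o(na,b) \leq n\tau'(a,b)+C
\end{equation}
with $C$ independent of $n$.

The first operator is $T_b$. On $L(a)_{a-v}$ it is a unit times $\eps^{-\langle v,b \rangle} \sum_k c_k(b) (-\eps)^{-k}$, so
$$
o(a,b) = \max \Big\{ \langle v,b \rangle + k \ \Big| \ c_k(b) \text{ is non-zero on } L(a)_{a-v} \Big\}.
$$
Lemma \ref{lem:thickening} now gives $o(pa,b) \geq p \cdot o(a,b)$ for all large primes $p$. Comparing with \eqref{eqn:upper}, we obtain $o = \tau'$. Finally, Lemma \ref{lem:thickening} for $L(b)$ and $k=0$ gives $pN(b) \subseteq N(pb)$, whence
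$$
p \cdot o(a,b) = p\tau'(a,b) \leq \tau'(a,pb) = o(a,pb) \leq p \tau(a,b)+C.
$$
Letting $p \rightarrow \infty$ yields $o = \tau$. \end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thickening}] Choose a functional \eqref{eqn:functionals} which does not vanish on $c_k(b)F$. Let $(\alpha_s,k_s)$ be its ordering and exponents, and let $(\alpha'_s,k'_s)$ be those of $F$. We write $n'_{rs} = n_{\alpha'_r\alpha'_s}$ and $[j]_+ = \max(j,0)$. For every $m \geq 1$, we construct a smooth projective variety $X_m$ with a vector bundle $\CE_m$, in three stages.

\medskip

\begin{enumerate}[leftmargin=*]

\item For $s = 1,\dots,n$ in turn, form the Grassmann bundle of rank $m$ quotients
$$
(\BC^m)^{\oplus [-\langle \alpha_s,a \rangle]_+} \oplus \bigoplus_{r<s, \ n_{sr}=1} \CL_r \twoheadrightarrow \CL_s.
$$
The source is non-zero, since otherwise \eqref{eqn:functionals} would vanish. As summands of $\CE_m$, take $k_s+[\langle \alpha_s,a \rangle]_+$ copies of $\Hom(\BC^m,\CL_s)$, and one copy of $\Hom(\CL_r,\CL_s)$ for all $r<s$ with $\alpha_r = \alpha_s$.

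\medskip

\item Let $\CV_\alpha = \bigoplus_{\alpha_s = \alpha} \CL_s$. For each $\alpha$, form the bundle of flags in $\CV_\alpha$ whose successive quotients have rank $m$, and label these quotients as $\CL'_s$ for $\alpha'_s = \alpha$. Add to $\CE_m$ a total of $k'_s$ copies of $\Hom(\BC^m,\CL'_s)$, and one copy of $\Hom(\CL'_s,\CL'_r)$ for all $r<s$ with $n'_{rs} = 1$.

\medskip

\item Let $\CV^\pm = (\BC^m)^{\oplus j_\pm} \oplus \bigoplus_\alpha \CV_\alpha^{\oplus [\pm \langle \alpha,b \rangle]_+}$, where $j_\pm \geq 1$ are chosen independently of $m$ so that $\rk \CV^- - \rk \CV^+ = m(k-1)$. Form the Grassmann bundle of rank $m$ subbundles $\CL \subseteq \CV^+$, and add $\Hom(\CL,\CV^-)$ to $\CE_m$.

\end{enumerate}

\medskip

Let $\mathsf{I}_m \in \BZ$ be the integral over $X_m$ of the Euler class of $\CE_m$. We compute it by pushing forward one stage at a time, ignoring signs.

By the Porteous formula, stage (3) contributes the $m \times m$ determinant of the classes $c_{mk+j-i}(\CV^- - \CV^+)$. In terms of the Chern roots of the $\CV_\alpha$, these classes are the polynomials $c_{mk+j-i}(b)$.

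Stage (2) contributes a symmetric polynomial $F^{(m)}$ of degree $m^2 \deg F$, and $F^{(1)} = F$. A push-forward from partial flags can be written as a push-forward from complete flags by inserting a monomial. Hence $F^{(m)}$ is a combination of elements \eqref{eqn:generators} for the ordering which repeats each $\alpha'_s$ exactly $m$ times, and so $F^{(m)} \in S_{mv}$.

For stage (1), recall that the push-forward from rank $m$ quotients of a bundle with Chern roots $w_1,w_2,\dots$ is
$$
g \mapsto \frac 1{m!} \int \frac {g(t_1,\dots,t_m) \prod_{i \neq j}(t_i-t_j)}{\prod_{i,j}(t_i-w_j)},
$$
with the contours surrounding all the $w_j$. Iterating this formula gives a combination of the functionals \eqref{eqn:functionals} attached to $ma$ and $mv$. For $m=1$ it gives the functional we started from. Thus $\mathsf{I}_1 \neq 0$. Moreover, if $\mathsf{I}_p \neq 0$, then
$$
\det \Big( c_{pk+j-i}(b) \Big)_{1 \leq i,j \leq p} \cdot F^{(p)}
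$$
is non-zero in $L(pa)$, and expanding along the first row proves the Lemma. It therefore suffices to prove the congruence \eqref{eqn:congruence}, which we do by Smith theory.

The Heisenberg group of order $p^3$ acts irreducibly on $\BC^p$, hence on $X_p$ and on all the bundles above. Its center acts by the same character on $\BC^p, \CL_s, \CL'_s, \CL$. So the action on $X_p$ and $\CE_p$ factors through $\Gamma = (\BZ/p)^2$. By Schur's lemma, the fixed locus is $X_1$, embedded by tensoring all spaces with $\BC^p$. Since $\End(\BC^p)$ is the sum of all characters $\chi$ of $\Gamma$, we have
$$
\CE_p|_{X_1} = \sum_\chi \CE_1 \otimes \chi, \qquad TX_p|_{X_1} = \sum_\chi TX_1 \otimes \chi
$$
in equivariant $K$-theory. The localization formula in $\Gamma$-equivariant cohomology with coefficients in $\BZ/p$ (see \cite{AP}) gives
$$
\mathsf{I}_p = \int_{X_1} e(\CE_1) \prod_{\chi \neq 1} \frac {e(\CE_1 \otimes \chi)}{e(TX_1 \otimes \chi)}
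$$
after inverting the non-nilpotent classes $c_1(\chi)$. As $\mathsf{I}_1 \neq 0$, we have $\rk \CE_1 = \dim X_1$. Therefore each fraction equals 1 plus terms of positive degree on $X_1$, and these terms are killed by $e(\CE_1)$. This proves \eqref{eqn:congruence}. \end{proof}

\bigskip

\section{Factorizations}
\label{sec:factorizations}

In this Section, we prove Theorems \ref{thm:main} and \ref{thm:refinement}. They will be reduced to Proposition \ref{prop:semisimple}, whose proof occupies the last three Subsections.

\subsection{Common refinements}

We first construct the refinement at the level of highest $\ell$-weights.

\medskip

\begin{proposition}
\label{prop:refinement}
In the setting of Theorem \ref{thm:refinement}, there exist $c_{jk} \in P_+$ such that
\begin{align*}
a_j &= c_{j1}+c_{j2}, & N(a_j) &= N(c_{j1})+N(c_{j2}), \\
b_k &= c_{1k}+c_{2k}, & N(b_k) &= N(c_{1k})+N(c_{2k}),
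\end{align*}
and $c_{jk} \perp c_{j'k'}$ whenever $(j,k) \neq (j',k')$.
\end{proposition}

\begin{proof} Since $K$ is factorial, there are $g_{jk} \in K$ with $[L(a_j)] = g_{j1}g_{j2}$ and $[L(b_k)] = g_{1k}g_{2k}$. Choose a total order on the group $P$ for which the simple $\ell$-roots are positive, and let $c_{jk}$ be the largest $\ell$-weight in $g_{jk}$. Then $c_{jk} \in P_+$, the class $[L(c_{jk})]$ occurs in $g_{jk}$, and the equalities on the left hold. By Proposition \ref{prop:valuative},
$$
N(a_j) = N(g_{j1})+N(g_{j2}) \supseteq N(c_{j1})+N(c_{j2}) \supseteq N(a_j),
$$
where the last inclusion holds because $L(a_j)$ is a subquotient of $L(c_{j1}) \otimes L(c_{j2})$. The same argument applies to $b_k$.

The first formula in \eqref{eqn:poles} now gives $o(a_j,y) = o(c_{j1},y)+o(c_{j2},y)$ for all $y \in P_+$, and the second gives $o(y,a_j) = o(y,c_{j1})+o(y,c_{j2})$. By (d), we obtain
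$$
0 = o(a_1,a_2)+o(a_2,a_1) = \sum_{k,k'} \Big( o(c_{1k},c_{2k'}) + o(c_{2k'},c_{1k}) \Big).
$$
All summands are non-negative, so $c_{1k} \perp c_{2k'}$. Using $b_1,b_2$ instead, we get $c_{j1} \perp c_{j'2}$. \end{proof}

\subsection{Simple tensor products}

For $y \in P_+$, let $\xi_y$ be any linear form on $P$ such that $\xi_y(v) = -\langle v,y \rangle$ for $v \in Q$. Thus $L(a)^{\xi_y}$ is the face on which the first maximum in \eqref{eqn:poles} is attained for $o(a,y)$.

\medskip

\begin{proposition}
\label{prop:semisimple}
Suppose that $a \perp b$, $a \perp c$ and $b \perp c$. Then there exists $y \in P_+$ with $y \perp c$, such that $(L(a) \otimes L(b))^{\xi_y}$ is semisimple over its face algebra.
\end{proposition}

\medskip

Let us assume this statement for the moment, and derive the main results.

\medskip

\begin{proposition}
\label{prop:hereditary}
Suppose that $a \perp b$, $a \perp c$, $b \perp c$ and $N(a+b) = N(a)+N(b)$. If $L(a+b) \otimes L(c)$ is simple, then so is $L(a) \otimes L(c)$.
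\end{proposition}

\begin{proof} Take $y$ as in Proposition \ref{prop:semisimple}, and let $\xi = \xi_y$. Let $W$ be the quotient of $L(a) \otimes L(b)$ by the largest submodule which does not contain the highest vector. Then every non-zero submodule of $W$ contains $L = L(a+b) \subseteq W$.

\medskip

\emph{Step 1: $W^\xi = L^\xi$.} By the assumption on polytopes, $L$ reaches the maximum of $\xi$ on $L(a) \otimes L(b)$. By Proposition \ref{prop:semisimple}, $L^\xi$ has an $H$-stable complement $W'$ in $W^\xi$. The submodule $UW'$ meets $W^\xi$ in $HW' = W'$. It therefore does not contain $L$, so it is zero.

\medskip

\emph{Step 2: every simple submodule $S \subseteq L(c) \otimes W$ equals $L(c) \otimes L$.} We argue in the spirit of \cite{KKKO}. Let $d = o(a,y)+o(b,y)$, which equals $o(a+b,y)$ by Theorem \ref{thm:poles}. The map $\eps^d R_{W,y}(u)$ is regular at $u=1$, and its value $r$ there is non-zero on $L \otimes L(y)$. The smallest subspace $W'' \subseteq W$ with $S \subseteq L(c) \otimes W''$ is a submodule, being the image of the map obtained from $S \rightarrow L(c) \otimes W$ by duality. So $W'' \supseteq L$, and $1 \otimes r$ does not vanish on $S \otimes L(y)$.

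Since $R_{c,y}(1)$ is invertible, it follows that $R_{L(c) \otimes W,y}(u)$ has a pole of order $d$ on $S$. By \eqref{eqn:subquotient} and Theorem \ref{thm:poles}, $S$ has an $\ell$-weight $a+b+c-v$ with $\langle v,y \rangle = d$. As $o(c,y) = 0$, this $\ell$-weight maximizes $\xi$ on $L(c) \otimes W$. By Step 1, it does not occur in $L(c) \otimes (W/L)$. Hence $S$ meets the simple module $L(c) \otimes L$, and so equals it.

\medskip

\emph{Step 3.} The map $L(a) \otimes |b\rangle \rightarrow W$ is injective. Indeed, its kernel is stable under the operators $e_{i,d} \otimes 1$ by \eqref{eqn:coproduct} and \eqref{eqn:triangular}, and it does not contain the highest vector. Thus, for any non-zero submodule $S \subseteq L(c) \otimes L(a)$, the image of $S \otimes L(b)$ in $L(c) \otimes W$ is non-zero. By Step 2 this image contains the highest vector, and hence so does $S$.

Therefore $L(c) \otimes L(a)$ has socle $L(a+c)$. By (b), the module $L(a) \otimes L(c)$ has head $L(a+c)$. The two modules are isomorphic because $a \perp c$, and $L(a+c)$ occurs in them with multiplicity one. So they are simple. \end{proof}

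\begin{proof}[Proof of Theorem \ref{thm:refinement}] Take $c_{jk}$ as in Proposition \ref{prop:refinement}. By (e), we have $c_{j1} \perp b_2$. Since $L(c_{11}+c_{21}) \otimes L(b_2)$ is simple, Proposition \ref{prop:hereditary} shows that $L(c_{j1}) \otimes L(b_2)$ is simple. Applying it again to $b_2 = c_{12}+c_{22}$, we find that $L(c_{j1}) \otimes L(c_{j2})$ is simple, hence isomorphic to $L(a_j)$. The statement for $L(b_j)$ follows by symmetry. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] Let $L_1 \otimes \dots \otimes L_n \cong L'_1 \otimes \dots \otimes L'_m$ be two prime factorizations of a simple module. Apply Theorem \ref{thm:refinement} with $L(a_1) = L_1$ and $L(b_1) = L'_1$. As $L_1$ is prime, either $c_{12} = 0$ or $c_{11} = 0$. In the first case $L_1$ is a tensor factor of $L'_1$, so $L_1 \cong L'_1$. In the second case $L_1$ is a tensor factor of $L'_2 \otimes \dots \otimes L'_m$, and we repeat the argument. Thus $L_1 \cong L'_k$ for some $k$. Removing these two factors leaves simple modules with the same highest $\ell$-weight, and we conclude by induction on $n$. \end{proof}

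\subsection{An isotropic face}

We now start the proof of Proposition \ref{prop:semisimple}. Let
$$
\CC = \{ y \in P_+ \ | \ y \perp c \}.
$$
By (e) this is a monoid, and we write $\BZ\CC$ for the group it generates. Choose $y \in \CC$ for which the face of $N(a)+N(b)$ maximizing $\xi = \xi_y$ has the smallest possible dimension. Let $\Lambda \subset Q$ be generated by the differences of $\ell$-weights of $L(a)^\xi$, and by those of $L(b)^\xi$. For $y' \in \CC$ and $k \gg 0$, the face attached to $ky+y'$ is the part of our face on which $\xi_{y'}$ is maximal. So the minimality of the dimension gives
\begin{equation}
\label{eqn:orthogonal}
\langle \Lambda, \BZ\CC \rangle = 0.
\end{equation}
Let $\Sigma$ be the set of simple subquotients of tensor products of copies of $L(a)$ and $L(b)$, which reach the maximum of $\xi$ on that tensor product. For $S \in \Sigma$, let $x_S$ be the top $\ell$-weight of $S^\xi$. The $\ell$-weights of $S^\xi$ lie in $x_S - (\Lambda \cap Q_+)$.

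\medskip

\begin{claim}
\label{claim:top}
Let $S \in \Sigma$. Then $x_S \in \BZ\CC$. Moreover, for every $x \in \BZ\CC$, the operator $T_x$ is a power of $\eps$ times an automorphism of $S^\xi[[\eps]]$.
\end{claim}

\begin{proof} Write $S = L(s)$, so that $s \in \CC$ by (e). It suffices to prove the second statement for $x = ky+y'$ with $y' \in \CC$ and $k \gg 0$, since such elements generate $\BZ\CC$. Recall that $\eps^{o(s,x)}T_x$ is regular. By Theorem \ref{thm:poles} and \eqref{eqn:orthogonal}, its eigenvalues on $S^\xi$ are units, as required.

Let $\Theta$ be the value of $\eps^{o(s,y)}T_y$ at $\eps = 0$. It is invertible on $S^\xi$, and nilpotent on the other $\ell$-weight spaces. Choose $k$ such that $\Theta^k$ kills the latter. Let $r$ be the leading coefficient of $R_{s,ky}(u)$, so that $\pr (r(m \otimes |ky\rangle)) = |ky\rangle \otimes \Theta^k m$. Here $\pr$ is taken with respect to the linear form $0$.

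Let $m_0$ span $S_{x_S}$. Then $w = r(m_0 \otimes |ky\rangle)$ is a non-zero $U^0$-eigenvector of $\ell$-weight $x_S+ky$. For any non-empty raising word $E$, the $\ell$-weight of $Em_0$ lies strictly above $x_S$, so it does not occur in $S^\xi$. Thus $\pr(Ew) = |ky\rangle \otimes \Theta^kEm_0 = 0$. By \eqref{eqn:cogeneration} reduced modulo $\eps$, the vector $w$ is killed by all $e_{\alpha,d}$. So $L(x_S+ky)$ is a subquotient of $L(ky) \otimes S$, and $x_S+ky \in \CC$ by (e). \end{proof}

\begin{claim}
\label{claim:isotropic}
The order \eqref{eqn:omega} vanishes on all blocks of $L^\xi \boxtimes (L')^\xi$, whenever $L,L' \in \{L(a),L(b)\}$.
\end{claim}

\begin{proof} We first show that $\Lambda_0 = \{ v \in \Lambda \ | \ \langle \Lambda,v \rangle = 0\}$ equals $\Lambda$. If not, choose $S = L(s) \in \Sigma$ and an $\ell$-weight $x_S - v$ of $S^\xi$ with $v \notin \Lambda_0$, such that $|v|$ is minimal among all such pairs.

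On $S^\xi \boxtimes S_{x_S}$, the operator \eqref{eqn:r} is a scalar multiple of $T_{x_S}$. Its eigenvalue on $S_{x_S} \boxtimes S_{x_S}$ is a unit, because $\omega$ is antisymmetric. So it is regular and invertible by Claim \ref{claim:top}. By Lemma \ref{lem:regular}, $R_{s,s}(u)$ specializes at $u=1$ to an $H$-linear endomorphism $\rho$ of $(S \otimes S)^\xi$.

By the minimality of $|v|$, the only blocks of total $\ell$-weight $2x_S-v$ are
$$
S_{x_S-v} \boxtimes S_{x_S} \quad \text{and} \quad S_{x_S} \boxtimes S_{x_S-v}.
$$
By \eqref{eqn:graded}, the first is a subspace of $(S \otimes S)_{2x_S-v}$ and the second is the corresponding quotient. The map $\rho$ induces an isomorphism from the subspace to the quotient, so it is not a scalar on this $\ell$-weight space.

Let $\lambda$ be the eigenvalue of $\rho$ on the line $(S \otimes S)_{2x_S}$. The image of $\rho - \lambda$ is an $H$-submodule which has the $\ell$-weight $2x_S-v$, but not $2x_S$. Hence there is $S' \in \Sigma$ with $x_{S'} = 2x_S-v'$ and $v' \in (\Lambda \cap Q_+) \setminus 0$, such that $x_{S'} - (v-v')$ is an $\ell$-weight of $(S')^\xi$. By Claim \ref{claim:top} and \eqref{eqn:orthogonal}, we have $v' \in \Lambda_0$. Thus $v-v' \notin \Lambda_0$, which contradicts minimality.

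So $\Lambda_0 = \Lambda$. Together with Claim \ref{claim:top} and \eqref{eqn:orthogonal}, this gives $\langle \Lambda,x \rangle = 0$ for every $\ell$-weight $x$ of $L(a)^\xi$ or $L(b)^\xi$. By \eqref{eqn:omega}, the order $\omega$ is then the same on all blocks of $L^\xi \boxtimes (L')^\xi$. For $L = L'$ it vanishes by antisymmetry. For $L \neq L'$, the product of the two top lines is an entire $\ell$-weight space of $L \otimes L'(u)$, and the $R$-matrix is regular and invertible on it because $a \perp b$. \end{proof}

\subsection{Residues revisited}

We next show that the Drinfeld coproduct has no poles on our face.

\medskip

\begin{claim}
\label{claim:lattices}
Let $L_1,\dots,L_n \in \{L(a),L(b)\}$ and $u_j = \exp(\eps_j)$. Then
\begin{equation}
\label{eqn:lattices}
\Big( L_1(u_1) \otimes \dots \otimes L_n(u_n) \Big)^\xi = L_1(u_1)^\xi \boxtimes \dots \boxtimes L_n(u_n)^\xi
\end{equation}
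as lattices over $\CO = \BC[[\eps_1,\dots,\eps_n]]$.
\end{claim}

\begin{proof} We use induction on $n$, and the notation of Lemma \ref{lem:regular}. Let $M$ be the product of the first $n-1$ factors, let $L = L_n(u_n)$, and let $R$ be the composition of normalized $R$-matrices. By Claims \ref{claim:top} and \ref{claim:isotropic} and the induction hypothesis, $R(\CN) \subseteq \CN'$. Hence $R(\CM) \subseteq \CM'$.

By \eqref{eqn:graded}, the determinant of the induced map $\CM_{\leq k} \rightarrow \CM'/\CM'_{\geq k+1}$ is a product of eigenvalues of operators \eqref{eqn:r}. These are units by Claim \ref{claim:isotropic}, so the map is bijective. Thus for any $w \in \CM$, there is $w' \in \CM_{\leq k}$ with $R(w-w') \in \CM'_{\geq k+1}$. Since $R$ is injective and preserves depth, $w'$ is the component of $w$ in depths $\leq k$. So $\CM$ is the direct sum of its homogeneous parts, and \eqref{eqn:graded} gives $\CM = M^\xi \boxtimes L^\xi$. \end{proof}

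\begin{claim}
\label{claim:degree}
The spaces $L(a)^\xi$ and $L(b)^\xi$ are concentrated in centered degree 0.
\end{claim}

\begin{proof} It suffices to treat $L(a)$. Let $C$ bound the centered degrees on $L(a)$, and let $a-v$ be an $\ell$-weight of $L(a)^\xi$. Take any $p \geq 1$ and any homogeneous $F \in S_{pv}$. We apply $F$ to the highest vector of $L(a)(u_1) \otimes \dots \otimes L(a)(u_p)$, where $u_j = \exp(j\eps)$.

The result has components in the blocks $\boxtimes_j L(a)_{a-v_j}$ with $\sum_j v_j = pv$, which forces each $a-v_j$ to lie in the face. Such a component is computed by expanding \eqref{eqn:coproduct shuffle} in the local variables $t$ of the $p$ factors, with coefficients in $\BC((\eps))$. Every term has total degree in $(t,\eps)$ at least
$$
\deg F + \sum_{j<k} \Big( \langle v_j,a \rangle - \nu(v_j,v_k) \Big) = \frac 12 \left( \dg F + \sum_j D(a,v_j) + \sum_{j<k} \omega(a,v_j;a,v_k) \right),
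$$
where $\dg F = 2\deg F - D(pa,pv)$. The last sum vanishes by Claim \ref{claim:isotropic}. A term survives only if its degree in the variables of the $j$-th factor is at most $(D(a,v_j)+C)/2$ for all $j$. Its degree in $\eps$ is then at least $(\dg F - pC)/2$. If $\dg F > pC$, we conclude from \eqref{eqn:lattices} that $F$ kills the highest vector of $L(a)^{\otimes p}$, and hence that of $L(pa)$.

Thus the centered degrees on $L(pa)_{pa-pv}$ are at most $pC$. On the other hand, we have $D(pa,pv) = p^2D(a,v)$. So if the centered degree $d$ occurs in $L(a)_{a-v}$, then Lemma \ref{lem:thickening} with $k=0$ shows that $p^2d$ occurs in $L(pa)_{pa-pv}$ for all large primes $p$. Therefore $d \leq 0$, and by symmetry $d = 0$. \end{proof}

By Claim \ref{claim:degree}, symmetric functions act by scalars on each $\ell$-weight space of
$$
V = L(a)^\xi \oplus L(b)^\xi.
$$
So \eqref{eqn:r} is a scalar on each block of $V \boxtimes V$, and it is regular and non-zero at $u=1$ by Claim \ref{claim:isotropic}. On the diagonal block $L(a)_{a-v} \boxtimes L(a)_{a-v}$, this scalar is $g(u)/g(u^{-1})$, where
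$$
g(u) = \frac {\prod_s a(u\gamma_s)}{\prod_{r,s} \zeta(u\gamma_s/\gamma_r)}.
$$
The order of $g$ at $u=1$ is congruent to $D(a,v)$ modulo 2, because the additional poles of Subsection \ref{sub:residues} come in pairs. By Claim \ref{claim:degree}, $D(a,v)$ is even. The same applies to $L(b)$, and so
\begin{equation}
\label{eqn:even}
\text{the value of \eqref{eqn:r} at } u=1 \text{ is } 1 \text{ on every diagonal block of } V \boxtimes V.
\end{equation}

\subsection{An algebraic group}

We can now finish the argument.

\begin{proof}[Proof of Proposition \ref{prop:semisimple}] Grade $V$ by placing $L(a)_{a-v}$ in degree $(1,0,v)$ and $L(b)_{b-v}$ in degree $(0,1,v)$. Let $\Xi \subset \BZ^2 \oplus Q$ be the free abelian group generated by the degrees which occur. The eigenvalue of \eqref{eqn:r} is multiplicative in $(a,v)$ and in $(b,v')$, so its value at $u=1$ defines a bicharacter $\chi$ of $\Xi$. We have $\chi(\theta,\theta')\chi(\theta',\theta) = 1$, and \eqref{eqn:even} shows that $\chi$ is alternating. Hence
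$$
\chi(\theta,\theta') = \eta(\theta,\theta')/\eta(\theta',\theta)
$$
for some bicharacter $\eta$.

Specialize \eqref{eqn:lattices} at $\eps_1 = \dots = \eps_n = 0$, and take the direct sum over all sequences $L_1,\dots,L_n$. This identifies
$$
\bigoplus_{L_1,\dots,L_n} (L_1 \otimes \dots \otimes L_n)^\xi
$$
with the vector space $V^{\otimes n}$. We rescale the identification by $\prod_{j<k} \eta(\theta_j,\theta_k)$ on the block of degrees $(\theta_1,\dots,\theta_n)$. Let $H_n \subseteq \End(V^{\otimes n})$ be the algebra generated by the parallel words and the projectors onto the $\Xi$-graded pieces. As $U^0$ acts by scalars on these pieces, Lemma \ref{lem:face} shows that $H_n$ restricts to the face algebra in each $\BZ^2$-degree. These algebras have three properties.

\medskip

\begin{enumerate}[leftmargin=*]

\item \emph{$H_n$ commutes with the symmetric group.} Indeed, the $R$-matrices of adjacent factors specialize to intertwiners on the faces, and our rescaling turns them into flips.

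\medskip

\item \emph{$H_{n+m} \subseteq H_n \otimes H_m$.} To see this, specialize \eqref{eqn:lattices} in two steps. First set the first $n$ parameters equal to $1$ and the last $m$ equal to $\exp(\eps)$. By \eqref{eqn:coproduct}, a parallel word then acts by an element of $(H_n \otimes H_m)((\eps))$. By \eqref{eqn:lattices} this element is regular, so we may set $\eps = 0$. The rescaling factor between the two groups of factors also lies in $H_n \otimes H_m$.

\medskip

\item Let $d = \dim V$. By (1) and (2), the algebra $H_{n+d}$ preserves $V^{\otimes n} \otimes \wedge^d V$. \emph{The resulting homomorphism $H_{n+d} \rightarrow H_n$ is surjective.} Indeed, its image contains the graded projectors. The line $\wedge^d V$ is homogeneous, so it is killed by all elements of $H_d$ of non-zero degree. By \eqref{eqn:coproduct}, a parallel raising word $E$ therefore acts on $V^{\otimes n} \otimes \wedge^d V$ as a non-zero multiple of $E \otimes 1$. Similarly, a parallel lowering word $F$ acts on $\wedge^d V \otimes V^{\otimes n}$ as a non-zero multiple of $1 \otimes F$. By (1), both subspaces give the same homomorphism.

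\end{enumerate}

\medskip

By (1), we may regard $H_n$ as a space of symmetric tensors in $\End(V)^{\otimes n}$. Let $J_n$ be its annihilator in the space of polynomials of degree $n$ on $\End(V)$, and let $J = \bigoplus_n J_n$. Then $J$ is an ideal by (2), and a coideal because each $H_n$ is a unital algebra. So $B = \BC[\End(V)]/J$ is a commutative bialgebra. Multiplication by $\det$ on $B$ is dual to the maps in (3), and so $B$ embeds in $B[\det^{-1}]$.

The latter is a bialgebra quotient of $\BC[GL(V)]$, hence a Hopf algebra (\cite{Ni}). It is reduced by Cartier's theorem, so it is the coordinate ring of an algebraic subgroup $G \subseteq GL(V)$. Thus $J_n$ is the set of polynomials of degree $n$ which vanish on $G$, which means that
$$
H_n = \mathrm{span} \{ g^{\otimes n} \ | \ g \in G \}.
$$
For $n=1$, this shows that $L(a)^\xi$ and $L(b)^\xi$ are irreducible representations of $G$. By Chevalley's theorem (\cite{Ch}), the tensor product of two finite-dimensional irreducible representations of any group in characteristic zero is semisimple. Taking $n=2$, we conclude that $(L(a) \otimes L(b))^\xi$ is semisimple over its face algebra. \end{proof}

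\bigskip

\section{Hecke algebras and general linear groups}
\label{sec:hecke}

We finish by transporting Theorem \ref{thm:main} through Schur-Weyl duality.

\subsection{Affine Hecke algebras}

Let $\mathcal{H}_n$ be the affine Hecke algebra of $GL_n$ with parameter $q^2$. A simple $\mathcal{H}_n$-module, $n \geq 1$, is called prime if it is not induced from $\mathcal{H}_{n'} \otimes \mathcal{H}_{n''}$ with $n',n'' \geq 1$.

\medskip

\begin{proposition}
\label{prop:hecke}
Every simple $\mathcal{H}_n$-module is induced from a unique multiset of prime modules.
\end{proposition}

\begin{proof} Fix $m > n$. By \cite{CP Hecke}, for each $k \leq n$ the finite-dimensional $\mathcal{H}_k$-modules are equivalent to those finite-dimensional $U_q(L\fsl_m)$-modules whose $U_q(\fsl_m)$-constituents are indexed by partitions of $k$. These equivalences take induction to tensor product.

Suppose that a simple $\mathcal{H}_k$-module corresponds to $L(a) \otimes L(b)$. Then the highest weights of the two factors are partitions of some $k'$ and $k''$ with $k'+k''=k$. Since $k',k''<m$, every smaller dominant weight is again a partition of $k'$, respectively $k''$. So both factors come from Hecke algebra modules. Thus prime modules correspond to prime modules, and Theorem \ref{thm:main} applies. \end{proof}

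\subsection{Parabolic induction}

The passage to $p$-adic groups is standard.

\begin{proof}[Proof of Corollary \ref{cor:gl}] By \cite{Z}, an irreducible representation is in a unique way a product of irreducible representations supported on distinct cuspidal lines $\{\rho \otimes |\det|^k\}_{k \in \BZ}$. In particular, a prime representation is supported on one line, and we may treat each line separately. By \cite{BK}, the representations supported on a given line correspond to modules over the algebras $\mathcal{H}_k$, compatibly with induction. The parameter $q^2$ is a power of the residue characteristic, so it is not a root of unity. The result now follows from Proposition \ref{prop:hecke}. \end{proof}

\end{document}
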